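# On the Minimax Regret of Convex Bandits with Quadratic and Polynomial Losses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the minimax regret of bandit optimization with convex quadratic losses, in $d$ dimensions over $T$ rounds, is $\min\{T,(dT)^{2/3},d^{5/4}\sqrt T\}$ up to a factor of order $\sqrt{\log T}$. This holds for stochastic and for adversarial losses. For long horizons, the best previous bounds were $\Omega(d\sqrt T)$ and $\tilde O(d^{3/2}\sqrt T)$. The lower bound holds on the Euclidean ball. It follows from a conditional van Trees inequality and a comparison of Fisher information with regret. The upper bound holds on every convex body and is attained by a policy that explores in few rounds. On the ball, against comparators of norm at most $1/2$, the same rate holds for convex polynomials of any fixed degree and, up to logarithms, for a class of analytic convex losses.

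## 1 Introduction

How much regret must a learner accept in order to minimize an unknown convex quadratic in $d$ variables, if each round reveals a single function value? A quadratic has order $d^2$ coefficients, but its minimizer has only $d$ coordinates. Linear losses cost $d\sqrt T$, and treating all the coefficients as unknowns gives regret $\tilde O(d^{3/2}\sqrt T)$. We show that neither exponent is correct.

The obstruction resembles one found by Ziemann and Sandberg (2020) in adaptive linear quadratic control. There the optimal policy may generate singular Fisher information. Any further information must then be paid for in regret, and van Trees' inequality turns this into a lower bound. In our problem the mechanism acts twice. Learning the curvature requires suboptimal actions, and as long as the curvature is unknown, learning the slope is expensive too.

**Contribution.** Define
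$$\rho(d,T)=\min\{T,\ (dT)^{2/3},\ d^{5/4}\sqrt T\}.$$
Let $R_T^*(K)$ be the minimax regret for convex quadratic losses on a convex body $K\subset\mathbb R^d$, and let $\mathbb B$ be the unit ball. Theorems 5 and 6 give universal constants $c,C>0$ such that, for all $d\ge2$ and $T\ge1$,
$$c\,\rho(d,T)\ \le\ R_T^*(\mathbb B)\ \le\ \sup_K R_T^*(K)\ \le\ C\sqrt{\log(eT)}\,\rho(d,T).\tag{1}$$
The lower bound uses one fixed loss with independent noise, while the upper bound allows the loss to change in every round. Theorem 6 and Corollary 7 extend the rate to higher degrees and to analytic losses.

For the lower bound, we write regret as a sum of two squared estimation errors (Lemma 1). One matrix $G_t$, built from the Fisher information of the posterior, controls both errors (Lemma 3). Lemma 4 then shows that regret bounds the growth of $\log\det G_t$.

For the upper bound, the policy usually plays the mean of a distribution, and it explores with probability about $d^{-1/2}$. Convexity makes the mean cheaper than a random sample. A small multiple of the estimated curvature therefore suffices to pay for the exploration.

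### 1.1 Related Work

Linear losses force regret of order $d\sqrt T$ (Dani et al., 2008), and so do well-conditioned quadratics (Shamir, 2013). To our knowledge, no larger lower bound was known for convex quadratics. The upper bound $\tilde O(d^{3/2}\sqrt T)$ follows by applying the linear bandit algorithm of Bubeck et al. (2012) to quadratic features on a net. Suggala et al. (2021, 2024) give efficient algorithms with larger exponents. For smooth losses on the ball, Saha and Tewari (2011) obtain $\tilde O((dT)^{2/3})$. For the concave quadratic losses of full-rank bandit PCA, the rate against an adaptive adversary is $d^{3/2}\sqrt T$ up to logarithms (Blanchard et al., 2026).

For general convex losses, regret $\tilde O(d^{3/2}\sqrt T)$ is attainable in the stochastic setting (Lattimore and György, 2023; Fokkema et al., 2024) and in the adversarial setting (Bakhtiari et al., 2026). The closest work to our lower bound is that of Rajaraman and Han (2026), who prove $\Omega(d^{4/3}\sqrt T)$ for Lipschitz convex losses. We take two ideas from them: hiding the minimizer on the graph of a random matrix, and tracking a partial trace of the posterior Fisher information. Their losses are soft maxima in which one branch masks the other. A quadratic cannot mask information in this way, and Theorem 6 shows that their exponent fails for our classes.

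In place of masking we use the information comparison idea of Ziemann and Sandberg (2020), with a log-determinant potential replacing their spectral perturbation argument. Earlier uses of van Trees' inequality for lower bounds include Gill and Levit (1995) and, for regret, Keskin and Zeevi (2014).

Our policy also has known ingredients. Log-determinant regularization of moment matrices appears in Zimmert and Lattimore (2022) and Liu et al. (2023). Hessian estimates from two independent directions appear in Suggala et al. (2021, 2024). Quadratic surrogates with damped curvature are used by Lattimore and György (2023) and Fokkema et al. (2024). The improved exponent comes from exploring rarely and setting the damping equal to the exploration probability.

### 1.2 Outline

Section 2 states the problem. Section 3 introduces the hard instances, and Section 4 studies their Fisher information. Section 5 contains the main results and Section 6 discusses what remains open. The appendices give all proofs.

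**Notation.** The Euclidean, operator and Frobenius norms are $\|\cdot\|$, $\|\cdot\|_{\rm op}$ and $\|\cdot\|_F$. The semidefinite order is $\preceq$. We put $L=\log(eT)$. The letters $c,C,C_0$ denote positive universal constants.

## 2 Problem Formulation

Let $K_0\subseteq K\subset\mathbb R^d$ be convex bodies, with $d\ge2$. Let $\mathcal C_k(K)$ be the set of polynomials of degree at most $k$ that are convex on $K$ and map $K$ into $[0,1]$. In round $t=1,\dots,T$, a randomized policy $\pi$ selects $a_t\in K$ and observes $Y_t$. We assume the following.

- **A1.** The loss $f_t$ belongs to $\mathcal C_k(K)$. It may depend on earlier rounds, but not on the policy's randomization in round $t$.
- **A2.** $Y_t\in[0,1]$. Its conditional mean, given the past, $f_t$ and that randomization, is $f_t(a_t)$.

We consider two settings.

- **S1.** $k=2$, $K$ is arbitrary and $K_0=K$.
- **S2.** $k\ge2$ is arbitrary, $K=\mathbb B$ and $K_0=\frac12\mathbb B$.

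**Example.** A seller posts prices $a$ for $d$ products with mean demand $b-Ba$, where $B+B^\top\succeq0$, and observes only total revenue. After normalization, negative revenue is a loss as in S1.

**Regret.** The regret of $\pi$ is
$$R_T^\pi=\max_{z\in K_0}\mathbf E\sum_{t=1}^T\big(f_t(a_t)-f_t(z)\big).$$
For losses fixed in advance, this is the usual regret against the best point in hindsight. The quantity $R_T^*(K)$ in (1) is its minimax value in S1.

## 3 Regret and Cumulative Regulation Error

Let $K=\mathbb B$ and $n=\lfloor d/2\rfloor$. Write $a=(x,y)$ with $x,y\in\mathbb R^n$, ignoring the last coordinate if $d$ is odd. The unknown parameter is $\theta=(W,u)$ in
$$\Theta=\{W\in\mathbb R^{n\times n}:\|W\|_{\rm op}\le1\}\times\{u\in\mathbb R^n:\|u\|\le1/3\}.$$
For $0<\beta,\varepsilon\le1/16$, define
$$f_\theta(a)=\tfrac12+\beta\|y-Wx\|^2+\varepsilon\big(\|x\|^2-2\langle u,x\rangle\big).\tag{2}$$
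The observations are $Y_t=f_\theta(a_t)+w_t$. The $w_t$ are independent, with density $q(w)=\frac{15}4(1-16w^2)^2$ on $[-\frac14,\frac14]$. This density has Fisher information $J=\int (q')^2/q=160$.

**Lemma 1.** *For $\theta\in\Theta$, we have $f_\theta\in\mathcal C_2(\mathbb B)$, with values in $[\frac14,\frac34]$. The point $(u,Wu)$ minimizes $f_\theta$ and lies in $\frac12\mathbb B$. With $e_t=y_t-Wx_t$,*
$$R_T^\pi(\theta)=\sum_{t=1}^T\mathbf E_\theta\big[\beta\|e_t\|^2+\varepsilon\|x_t-u\|^2\big].\tag{3}$$

The learner thus faces a memoryless regulation problem. It should steer $x_t$ to the unknown set point $u$, while choosing $y_t$ to cancel the unknown response $Wx_t$.

## 4 Fisher Information Theory

The sensitivities of an observation are
$$\nabla_Wf_\theta(a_t)=-2\beta e_tx_t^\top,\qquad \nabla_uf_\theta(a_t)=-2\varepsilon x_t.\tag{4}$$
At the optimal action the first vanishes, and the second points in one fixed direction. Optimal play is therefore uninformative in the sense of Ziemann and Sandberg (2020). To quantify this, we draw $\theta$ from a prior.

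**Lemma 2.** *There is a density $\lambda$ supported in $\Theta$, with $\sqrt\lambda$ Lipschitz on $\mathbb R^{n^2+n}$, such that*
$$\mathbf E\|\nabla_W\log\lambda\|_F^2\le320n^3,\qquad \mathbf E\|\nabla_u\log\lambda\|^2\le1152n^2.$$

Let $\mathcal F_t$ be generated by the policy's random seed and $Y_1,\dots,Y_{t-1}$, so that $a_t$ is $\mathcal F_t$-measurable. The posterior density is
$$\lambda_t(\theta)\propto\lambda(\theta)\prod_{j<t}q\big(Y_j-f_\theta(a_j)\big).$$
Let $S_t=\nabla_W\log\lambda_t(\theta)\in\mathbb R^{n\times n}$ and $V_t=\nabla_u\log\lambda_t(\theta)\in\mathbb R^n$ be its scores at the true parameter. Define
$$G_t=I_n+\frac1{n^2}\mathbf E[S_t^\top S_t\mid\mathcal F_t]+\frac1n\mathbf E[V_tV_t^\top\mid\mathcal F_t].\tag{5}$$
The next lemma is a conditional van Trees inequality for both terms of (3).

**Lemma 3.** *Almost surely,*
$$\mathbf E[\|e_t\|^2\mid\mathcal F_t]\ge x_t^\top G_t^{-1}x_t,\qquad \mathbf E[\|x_t-u\|^2\mid\mathcal F_t]\ge(\det G_t)^{-1/n}.$$

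### 4.1 Regret Bounds Information

Let $\bar R=\int R_T^\pi(\theta)\lambda(\theta)\,d\theta$ be the Bayes regret.

**Lemma 4.** *For every policy and every $t\le T$,*
$$\frac1n\mathbf E\log\det G_t\le\log1473+4J\Big(\frac{\beta}{n^3}+\frac{\varepsilon^2}{\beta n^2}\Big)\bar R.$$

The first term in the parentheses accounts for information about $W$, and the second for information about $u$. A policy may learn $W$ in a few data-dependent directions and then explore them cheaply. The log-determinant gives only logarithmic credit for such concentrated information.

## 5 Main Results

Our first result holds for all dimensions and horizons, with no logarithmic loss.

**Theorem 5.** *For every $d\ge2$, $T\ge1$ and policy $\pi$ on $\mathbb B$, some instance (2) satisfies*
$$R_T^\pi(\theta)\ge c\,\rho(d,T).$$
*The same bound holds for some deterministic sequence in $\mathcal C_2(\mathbb B)$ observed without noise. In both cases the best action lies in $\frac12\mathbb B$.*

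The second result matches it.

**Theorem 6.** *Assume A1 and A2. In each of S1 and S2 there is a policy with*
$$R_T^\pi\le C\min\big\{T,\ (k^8d^2L)^{1/3}T^{2/3},\ k^5d^{5/4}\sqrt{TL}\big\}\le Ck^5\sqrt L\,\rho(d,T).$$

The polynomial dependence on $k$ allows us to pass to analytic losses. Let $\mathcal A$ consist of the convex functions $f:\mathbb B\to[0,1]$ of the form $f=\sum_{j\ge0}f^{(j)}$, where $f^{(j)}$ is a homogeneous polynomial of degree $j$ with $\sup_{\mathbb B}|f^{(j)}|\le2^{-j}$. After scaling by a constant, this class contains averages of logistic or exponential losses with features in $\mathbb B$.

**Corollary 7.** *For sequences in $\mathcal A$ fixed in advance, with A2 and $K_0=\frac12\mathbb B$, the minimax regret lies between $c\,\rho(d,T)$ and $CL^{11/2}\rho(d,T)$.*

The instances (2) have Hessians of norm at most one. Theorem 5 therefore also shows that the rate $(dT)^{2/3}$ of Saha and Tewari (2011) is optimal, up to logarithms, for smooth convex losses on the ball when $d^2\le T\le d^{7/2}$.

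**Dimensional Dependence.** Three scales appear in the lower bound. Learning $W$ costs regret $n^3/\beta$. Learning $u$ without knowing $W$ costs $\beta n^2/\varepsilon^2$. Learning neither costs $\varepsilon T$. These agree when $\beta=\sqrt n\,\varepsilon$ and $\varepsilon=n^{5/4}/\sqrt T$. For $T$ below order $n^{7/2}$, boundedness of the loss caps $\beta$, and the middle regime of $\rho$ results.

In the upper bound, exploring with probability $\gamma$ gives gradient and Hessian estimates with second moments of order $d/\gamma$ and $d^2/\gamma$. The Hessian is needed only with weight $\gamma$. The combined second moment is then $d/\gamma+\gamma d^2$, which is of order $d^{3/2}$ at $\gamma=d^{-1/2}$. The regularizer contributes a factor $dL$, giving regret $\sqrt{dL\cdot d^{3/2}T}$.

**Outline of the Proofs.**

- Lemmas 1, 3 and 4 combine into an inequality with $\bar R$ on both sides. Solving it gives Theorem 5 (Appendix A).
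- For Theorem 6, we construct a quadratic minorant of each loss whose average pays for exploration (Appendix B).
- The minorant is estimated without bias from one function value, using interpolation along segments.
- Follow-the-regularized-leader over first and second moments controls the regret on these minorants.

## 6 Discussion and Conclusion

Convex quadratic bandits are harder than linear bandits by a factor $d^{1/4}$, and adversarial quadratics are no harder than stochastic ones, up to logarithms. The extra factor is entirely a cost of exploration: if the losses of the queries are not counted, error $\tilde O(d/\sqrt T)$ is attainable (Remark 11).

Several questions remain. For $k>2$ our policy needs room between the comparator set and the boundary, and we do not know the rate for $K_0=K$ on a general body. We have not settled the logarithmic factor in (1), nor analyzed the computational cost of the policy. Our results also do not determine the exponent for general stochastic convex losses. They do show that an exponent above $5/4$ cannot come from polynomials of polylogarithmic degree, or from the class $\mathcal A$, with minimizers in $\frac12\mathbb B$.

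## References

- A. Bakhtiari, K. Jamieson, T. Lattimore, L. Ratliff. Adversarial bandit convex optimization with $d^{3/2}\sqrt n$ regret. arXiv:2611.33531, 2026.
- M. Blanchard, D. Ostrovskii, A. Saha. Bandit PCA with minimax optimal regret. arXiv:2607.10936, 2026.
- S. Bubeck, N. Cesa-Bianchi, S. Kakade. Towards minimax policies for online linear optimization with bandit feedback. COLT, 2012.
- V. Dani, T. Hayes, S. Kakade. Stochastic linear optimization under bandit feedback. COLT, 2008.
- K. Davidson, S. Szarek. Local operator theory, random matrices and Banach spaces. In *Handbook of the Geometry of Banach Spaces*, 2001.
- H. Fokkema, D. van der Hoeven, T. Lattimore, J. Mayo. Online Newton method for bandit convex optimisation. COLT, 2024.
- R. Gill, B. Levit. Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli*, 1995.
- N. B. Keskin, A. Zeevi. Dynamic pricing with an unknown demand model: asymptotically optimal semi-myopic policies. *Operations Research*, 2014.
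- J. Kiefer, J. Wolfowitz. The equivalence of two extremum problems. *Canadian Journal of Mathematics*, 1960.
- T. Lattimore, A. György. A second-order method for stochastic bandit convex optimisation. COLT, 2023.
- H. Liu, C.-Y. Wei, J. Zimmert. Bypassing the simulator: near-optimal adversarial linear contextual bandits. NeurIPS, 2023.
- N. Rajaraman, Y. Han. The price of hidden curvature: improved lower bounds for bandit convex optimization. arXiv:2607.18652, 2026.
- T. Rivlin. *Chebyshev Polynomials*. Wiley, 1990.
- A. Saha, A. Tewari. Improved regret guarantees for online smooth convex optimization with bandit feedback. AISTATS, 2011.
- O. Shamir. On the complexity of bandit and derivative-free stochastic convex optimization. COLT, 2013.
- A. Suggala, P. Ravikumar, P. Netrapalli. Efficient bandit convex optimization: beyond linear losses. COLT, 2021.
- A. Suggala, Y. J. Sun, P. Netrapalli, E. Hazan. Second order methods for bandit optimization and control. COLT, 2024.
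- I. Ziemann, H. Sandberg. On uninformative optimal policies in adaptive LQR with unknown B-matrix. arXiv, 2020; L4DC, 2021.
- J. Zimmert, T. Lattimore. Return of the bias: almost minimax optimal high probability bounds for adversarial linear bandits. COLT, 2022.

## Appendix A. Proof of Theorem 5

We first derive the theorem and then prove the four lemmas on which it rests.

**Proof of Theorem 5.** By (3), the second inequality of Lemma 3 and Jensen's inequality,
$$\bar R\ge\varepsilon\sum_{t=1}^T\exp\Big(-\frac1n\mathbf E\log\det G_t\Big).$$
Lemma 4 now gives
$$\bar R\ge\frac{\varepsilon T}{1473}\exp\Big(-4J\Big(\frac\beta{n^3}+\frac{\varepsilon^2}{\beta n^2}\Big)\bar R\Big).\tag{6}$$
Put $\varepsilon_0=\rho(n,T)/T$ and $\beta_0=\min\{1,\sqrt n\,\varepsilon_0\}$. By the definition of $\rho$,
$$\frac{\beta_0\varepsilon_0T}{n^3}\le\frac{\varepsilon_0^2T}{n^{5/2}}\le1,\qquad \frac{\varepsilon_0^3T}{\beta_0n^2}=\max\Big\{\frac{\varepsilon_0^3T}{n^2},\frac{\varepsilon_0^2T}{n^{5/2}}\Big\}\le1.$$
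Choose $\varepsilon=\varepsilon_0/36$ and $\beta=\beta_0/36$. If $\bar R\le\varepsilon T$, the exponent in (6) is at least $-8J/36^2>-1$. Hence in all cases
$$\bar R\ge\frac{\varepsilon T}{1473\,e}=\frac{\rho(n,T)}{36\cdot1473\,e}.$$
Since $n\ge d/3$, we have $\rho(n,T)\ge3^{-5/4}\rho(d,T)$. Some $\theta\in\Theta$ has regret at least $\bar R$, which proves the first claim.

For the second, regard $f_t=f_\theta+w_t$ as the loss. It belongs to $\mathcal C_2(\mathbb B)$, is observed exactly, and has the same minimizer and the same regret as $f_\theta$. Some realization of $(w_1,\dots,w_T)$ gives at least the average regret. ∎

**Proof of Lemma 1.** Convexity is clear. On $\mathbb B$ we have $\|y-Wx\|^2\le2$ and $-\frac19\le\|x\|^2-2\langle u,x\rangle\le\frac53$, which gives the range. Completing the square yields
$$f_\theta(a)-f_\theta(u,Wu)=\beta\|y-Wx\|^2+\varepsilon\|x-u\|^2.$$
Finally, $\|(u,Wu)\|\le\sqrt2/3<1/2$. ∎

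**Proof of Lemma 2.** Let $\varphi$ be the $N(0,\sigma^2I_N)$ density. Let $|\cdot|$ be a norm on $\mathbb R^N$ with $|v|\le\|v\|$ and $\int|v|\varphi\le r/4$. Define
$$\chi(v)=\min\{1,\max\{0,2-2|v|/r\}\}.$$
This function is $(2/r)$-Lipschitz and vanishes for $|v|\ge r$. By Markov's inequality, $Z=\int\chi^2\varphi\ge1/2$. The density $\chi^2\varphi/Z$ has a Lipschitz square root, and its score is $-v/\sigma^2+2\nabla\chi/\chi$. The second moment of the score is therefore at most
$$\frac1Z\Big(\frac{2N}{\sigma^2}+\frac{32}{r^2}\Big)\le\frac{4N}{\sigma^2}+\frac{64}{r^2}.$$

For $W$, use the operator norm with $N=n^2$, $r=1$ and $\sigma=1/(8\sqrt n)$. The hypothesis holds because an $n\times n$ standard Gaussian matrix has expected operator norm at most $2\sqrt n$ (Davidson and Szarek, 2001). For $u$, use the Euclidean norm with $N=n$, $r=1/3$ and $\sigma=1/(12\sqrt n)$. The resulting bounds are $256n^3+64$ and $576n^2+576$. Take $\lambda$ to be the product of the two densities. ∎

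**Proof of Lemma 3.** Let $\psi_t=q'(w_t)/q(w_t)$. This variable is independent of $(\theta,\mathcal F_t)$, with mean zero and variance $J$. Differentiating the posterior and using (4) gives
$$S_{t+1}=S_t+2\beta\psi_te_tx_t^\top,\qquad V_{t+1}=V_t+2\varepsilon\psi_tx_t.\tag{7}$$
In particular, the scores are square integrable.

Write $\mathbf E_t=\mathbf E[\,\cdot\mid\mathcal F_t]$. The density $\lambda_t$ is the square of a compactly supported Lipschitz function. Integration by parts therefore gives $\mathbf E_t[g\,\partial_i\log\lambda_t]=-\mathbf E_t[\partial_ig]$ for every affine function $g$ of $\theta$. Apply this to the coordinates of $y_t-Wx_t$ and of $x_t-u$. For any $\mathcal F_t$-measurable $z\in\mathbb R^n$, we obtain
$$\mathbf E_t\langle e_t,S_tz\rangle=n\langle x_t,z\rangle,\qquad \mathbf E_t[(x_t-u)V_t^\top]=I_n.$$

Take $z=G_t^{-1}x_t$. By (5), $\mathbf E_t\|S_tz\|^2\le n^2x_t^\top G_t^{-1}x_t$. The Cauchy–Schwarz inequality then gives
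$$n^2(x_t^\top G_t^{-1}x_t)^2\le\mathbf E_t\|e_t\|^2\cdot n^2x_t^\top G_t^{-1}x_t,$$
which proves the first claim.

Similarly, $\mathbf E_t\langle x_t-u,G_t^{-1}V_t\rangle=\operatorname{tr}G_t^{-1}$, and (5) gives $\mathbf E_t\|G_t^{-1}V_t\|^2\le n\operatorname{tr}G_t^{-1}$. By the Cauchy–Schwarz and arithmetic–geometric mean inequalities,
$$\mathbf E_t\|x_t-u\|^2\ge\tfrac1n\operatorname{tr}G_t^{-1}\ge(\det G_t)^{-1/n}.\qquad∎$$

**Proof of Lemma 4.** Put $\Delta_t=\mathbf E_t\|e_t\|^2$. When we expand the second moments in (7), the cross terms vanish because $\psi_t$ is centered and independent of $(\theta,\mathcal F_t)$. The tower property gives
$$\mathbf E_tG_{t+1}=G_t+4J\Big(\frac{\beta^2\Delta_t}{n^2}+\frac{\varepsilon^2}n\Big)x_tx_t^\top.$$
By concavity of $\log\det$,
$$\mathbf E_t\log\det G_{t+1}\le\log\det G_t+4J\Big(\frac{\beta^2\Delta_t}{n^2}+\frac{\varepsilon^2}n\Big)x_t^\top G_t^{-1}x_t.$$
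The last factor is at most $1$, since $G_t\succeq I_n$. It is also at most $\Delta_t$, by Lemma 3. We use the first bound on the $\beta^2$ term and the second on the $\varepsilon^2$ term:
$$\mathbf E_t\log\det G_{t+1}\le\log\det G_t+4J\Big(\frac{\beta}{n^2}+\frac{\varepsilon^2}{\beta n}\Big)\beta\Delta_t.$$
By (3), $\sum_t\beta\,\mathbf E\Delta_t\le\bar R$. By Lemma 2, $\operatorname{tr}G_1\le1473n$, so $\log\det G_1\le n\log1473$. Summing over rounds and dividing by $n$ proves the lemma. ∎

## Appendix B. Proof of Theorem 6

The policy has parameters $\eta>0$, $\gamma,\kappa\in(0,1]$ and $0\le\alpha\le\min\{\gamma,k^{-2}\}$. It also uses two constants:
$$(s,\delta)=(1,\tfrac12)\ \text{ in S1},\qquad (s,\delta)=\Big(\frac1{3k^2},\frac1{4k^4}\Big)\ \text{ in S2}.$$

**Interpolation.** The Markov brothers' inequality states that $\max_{[0,1]}|P'|\le2k^2\max_{[0,1]}|P|$ for every polynomial $P$ of degree at most $k$ (Rivlin, 1990). On this finite-dimensional space, the dual unit ball is the convex hull of the signed point evaluations. Hence there are random pairs $(r_i,\omega_i)\in[0,1]\times\mathbb R$ with $|\omega_1|\le2k^2$ and $|\omega_2|\le3k^2$ such that, for all such $P$,
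$$\mathbf E[\omega_1P(r_1)]=P'(0),\qquad \mathbf E[\omega_2P(r_2)]=P(0)+P'(0)+\delta P''(0).\tag{8}$$
Indeed, the second functional equals $P(1)$ in S1, and has norm at most $2+2k^2\le3k^2$ in S2.

**Moments.** For $z\in\mathbb R^d$ let $\tilde z=(1,z)$. For a probability measure $p$ on $K_0$ let $M(p)=\int\tilde z\tilde z^\top dp$. Let $\nu$ maximize $\det M(p)$. The theorem of Kiefer and Wolfowitz (1960) states that
$$\tilde z^\top M(\nu)^{-1}\tilde z\le d+1\qquad\text{for all }z\in K_0.\tag{9}$$
Let $\mathcal P$ be the set of measures $(1-\kappa)p+\kappa\nu$, with $p$ a probability measure on $K_0$.

**The Policy.** In round $t$, given quadratic functions $\hat\ell_1,\dots,\hat\ell_{t-1}$, proceed as follows.

1. Choose, measurably,
$$p_t\in\arg\min_{p\in\mathcal P}\Big\{\eta\sum_{j<t}\int\hat\ell_j\,dp-\log\det M(p)\Big\}.$$
Let $m$ be its mean. Factor its covariance as $AA^\top$, where $A$ is invertible with orthogonal columns.

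2. Define a random vector $\zeta$. In S1, let $\zeta=A^{-1}(Z-m)$ with $Z\sim p_t$. In S2, let $\zeta$ be uniform on $[-\sqrt3s,\sqrt3s]^d$.

3. With probability $1-\gamma$, play $m$ and set $\hat\ell_t=0$.

4. Otherwise draw copies $\zeta_0,\zeta_1,\zeta_2$ of $\zeta$ and the two pairs in (8), all independently. Choose a row of the table uniformly at random, play $m+A\xi$, and set
$$\hat\ell_t(m+Av)=\frac{3Y_t}\gamma\Big(\langle g,v\rangle+\tfrac12v^\top Hv\Big).$$

| Row | $\xi$ | $g$ | $H$ |
|---|---|---|---|
| (a) | $r_1\zeta_1$ | $(1-\alpha)\omega_1\zeta_1/s^2$ | $0$ |
| (b) | $(1-r_2)\zeta_0+r_2r_1\zeta_1$ | $\alpha\omega_1\omega_2\zeta_1/s^2$ | $0$ |
| (c) | $(1-r_2)\zeta_0+r_2(\zeta_1+\zeta_2)/2$ | $0$ | $2\alpha\omega_2(\zeta_1\zeta_2^\top+\zeta_2\zeta_1^\top)/s^4$ |

In both settings,
$$\mathbf E\zeta=0,\qquad \mathbf E\zeta\zeta^\top=s^2I,\qquad \|\zeta\|^2\le3s^2d/\kappa,\qquad m+A\zeta\in K.\tag{10}$$
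In S1 the norm bound follows from (9) and $M(p_t)\succeq\kappa M(\nu)$, because $\tilde z^\top M(p_t)^{-1}\tilde z=1+\|A^{-1}(z-m)\|^2$. In S2 the inclusion follows from $\|m\|\le\frac12$ and $\|A\zeta\|^2\le3s^2\operatorname{tr}(AA^\top)\le3s^2/4$. Each $\xi$ is a convex combination of $0,\zeta_0,\zeta_1,\zeta_2$, so all actions lie in $K$.

For the analysis, put $F(v)=f_t(m+Av)$ and
$$Q(v)=\mathbf E_\zeta\big[F(\zeta)+\langle\nabla F(\zeta),v-\zeta\rangle+\delta(v-\zeta)^\top\nabla^2F(\zeta)(v-\zeta)\big].$$
Define the quadratic surrogate and the estimate matrix by
$$\ell_t(m+Av)=(1-\alpha)\big(F(0)+\langle\nabla F(0),v\rangle\big)+\alpha Q(v),\qquad N_t=\frac{3Y_t}{2\gamma}\begin{pmatrix}0&g^\top\\ g&H\end{pmatrix},$$
with $N_t=0$ in step 3. In this appendix, $\mathbf E_t$ conditions on the past and on $f_t$.

**Proof of Theorem 6.** We use Lemmas 8–10 below. Fix $z\in K_0$, and let $p^*\in\mathcal P$ be the mixture of the point mass at $z$ and $\nu$, with weights $1-\kappa$ and $\kappa$. By Lemma 8, $\int\ell_t\,dp^*\le f_t(z)+\kappa$, and so
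$$\mathbf E_tf_t(a_t)-f_t(z)\le\int\ell_t\,d(p_t-p^*)+\gamma-\alpha+\kappa.$$
By Lemma 9, we may replace $\ell_t$ by $\hat\ell_t$ in expectation. Provided that $\eta\|N_t\|_F\le\frac12$ always holds, Lemma 10 gives
$$R_T^\pi\le(\gamma-\alpha+\kappa)T+\frac{2d\log(1/\kappa)}\eta+C_0\eta T\,\frac{k^8d+\alpha^2k^{12}d^2}\gamma.\tag{11}$$

We tune the parameters in two ways. In each, we may assume $\kappa\le1$, since otherwise the trivial bound $R_T^\pi\le T$ gives $R_T^\pi\le\kappa T$. In each, $\log(1/\kappa)\le L$.

First take
$$\alpha=\gamma=\frac1{k^2\sqrt d},\qquad \kappa=k^5d^{5/4}\sqrt{L/T},\qquad \eta=\frac{\kappa}{4C_0k^{10}d^{3/2}}.$$
Lemma 9 gives $\|N_t\|_F\le2C_0k^6d/\kappa$, so the proviso holds. The three terms of (11) are at most $\kappa T$, $8C_0\kappa T$ and $\kappa T/2$.

Next take
$$\alpha=0,\qquad \gamma=\kappa=(k^8d^2L/T)^{1/3},\qquad \eta=\frac{\kappa^2}{4C_0k^8d}.$$
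Now $\|N_t\|_F\le C_0k^4\sqrt d\,\kappa^{-3/2}$, and the proviso holds again. The three terms are at most $2\kappa T$, $8C_0\kappa T$ and $\kappa T/4$.

Using the better of the two choices proves the theorem. ∎

The first auxiliary lemma shows that the surrogate pays for exploration when $\alpha=\gamma$.

**Lemma 8.** *We have $\ell_t\le f_t$ on $K$, and*
$$\mathbf E_tf_t(a_t)\le\int\ell_t\,dp_t+\gamma-\alpha.$$

**Proof.** We first establish two facts:
$$Q(v)\le F(v)\ \text{ whenever }m+Av\in K,\qquad \int Q\big(A^{-1}(z-m)\big)\,dp_t(z)\ge\mathbf EF(\zeta).\tag{12}$$
In S1 we have $Q=F$, and both hold with equality.

In S2, the polynomial $P(r)=F((1-r)\zeta+rv)$ is convex on $[0,1]$. Thus $P(r)-P(0)-rP'(0)$ is nonnegative and nondecreasing there. Applying the Markov brothers' inequality twice to this difference gives
$$P''(0)\le4k^4\big(P(1)-P(0)-P'(0)\big).$$
That is, $P(0)+P'(0)+\delta P''(0)\le F(v)$. Averaging over $\zeta$ proves the first fact.

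Under $p_t$, the vector $A^{-1}(z-m)$ has mean zero and identity covariance. Since $\nabla^2F(\zeta)\succeq0$, the integral in (12) is at least
$$\mathbf E\big[F(\zeta)-\langle\nabla F(\zeta),\zeta\rangle+\delta\operatorname{tr}\nabla^2F(\zeta)\big].$$
Integration by parts on $[-\sqrt3s,\sqrt3s]$ gives
$$\mathbf E[\zeta_i\,\partial_iF(\zeta)]=\mathbf E\Big[\frac{3s^2-\zeta_i^2}2\,\partial_i^2F(\zeta)\Big]\le\frac{3s^2}2\,\mathbf E\,\partial_i^2F(\zeta),$$
where, in this display only, $\zeta_i$ denotes the $i$th coordinate of $\zeta$. As $3s^2/2\le\delta$, the second fact follows.

Tangent planes lie below $F$, so (12) gives $\ell_t\le f_t$. It also gives
$$\int\ell_t\,dp_t\ge(1-\alpha)F(0)+\alpha\,\mathbf EF(\zeta).$$
By Jensen's inequality, $F(0)\le\mathbf EF(\zeta)$. Each $\xi$ is a convex combination of $0$ and copies of $\zeta$, with coefficients independent of those copies. Hence $\mathbf EF(\xi)\le\mathbf EF(\zeta)$, and
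$$\mathbf E_tf_t(a_t)\le(1-\gamma)F(0)+\gamma\,\mathbf EF(\zeta).$$
Subtract the two displays and use $\mathbf EF(\zeta)-F(0)\le1$. ∎

**Lemma 9.** *We have $\mathbf E_t\hat\ell_t=\ell_t-\ell_t(m)$. Moreover, for a universal $C_0\ge1$,*
$$\mathbf E_t\|N_t\|_F^2\le C_0\frac{k^8d+\alpha^2k^{12}d^2}\gamma,\qquad \|N_t\|_F\le\frac{C_0}\gamma\Big(k^4\sqrt{\frac d\kappa}+\frac{\alpha k^6d}\kappa\Big).$$

**Proof.** Each row is chosen with probability $\gamma/3$, which cancels the factor $3/\gamma$. By A2, we may replace $Y_t$ by $F(\xi)$ when computing means.

For row (a), (8) and (10) give
$$\mathbf E[\omega_1\zeta_1F(r_1\zeta_1)]=\mathbf E[\zeta_1\langle\nabla F(0),\zeta_1\rangle]=s^2\nabla F(0).$$
This row contributes $(1-\alpha)\nabla F(0)$ to the linear coefficient.

By (8), $\mathbf E[\omega_2F((1-r_2)\zeta_0+r_2v)]=Q(v)$ for every $v$. Row (b) therefore contributes
$$\alpha s^{-2}\,\mathbf E[\omega_1\zeta_1Q(r_1\zeta_1)]=\alpha\nabla Q(0).$$

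For row (c), expand the quadratic $Q((\zeta_1+\zeta_2)/2)$ and multiply by $\zeta_1\zeta_2^\top$. Since $\zeta_1$ and $\zeta_2$ are independent and centered, only the mixed term $\frac14\zeta_1^\top(\nabla^2Q)\zeta_2$ survives the expectation. Hence
$$\mathbf E\big[\zeta_1\zeta_2^\top Q((\zeta_1+\zeta_2)/2)\big]=\tfrac14s^4\nabla^2Q,$$
and the row contributes $\alpha\nabla^2Q$ to the Hessian. This proves the first claim.

Finally, $\alpha\le k^{-2}$ and $1/s\le3k^2$, so in every row
$$\|g\|\le18k^4\frac{\|\zeta_1\|}s,\qquad \|H\|_F\le108\,\alpha k^6\frac{\|\zeta_1\|\|\zeta_2\|}{s^2}.$$
Also $\|N_t\|_F\le3(\|g\|+\|H\|_F)/\gamma$, and $N_t=0$ with probability at least $1-\gamma$. Both bounds now follow from (10) and the independence of $\zeta_1$ and $\zeta_2$. ∎

The last lemma is the standard log-determinant regret bound, which we prove for completeness.

**Lemma 10.** *If $\eta\|N_t\|_F\le\frac12$ for all $t$, then every $p^*\in\mathcal P$ satisfies*
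$$\sum_{t=1}^T\int\hat\ell_t\,d(p_t-p^*)\le\frac{(d+1)\log(1/\kappa)}\eta+\eta\sum_{t=1}^T\|N_t\|_F^2.$$

**Proof.** The objective in step 1 depends on $p$ only through $M(p)$. Write it as $\Phi_t(M(p))$, and let $M_t=M(p_t)$, also for $t=T+1$. The function $\Phi_t$ is linear plus $-\log\det$, and the feasible matrices form a convex set.

Let
$$\Gamma=\begin{pmatrix}1&0\\ m&A\end{pmatrix},\qquad X=\Gamma^{-1}M_{t+1}\Gamma^{-\top}.$$
Then $M_t=\Gamma\Gamma^\top$, $\int\hat\ell_t\,dp_t=\operatorname{tr}N_t$ and $\int\hat\ell_t\,dp_{t+1}=\operatorname{tr}(N_tX)$. First-order optimality of $M_t$ gives
$$\Phi_t(M_{t+1})\ge\Phi_t(M_t)+\operatorname{tr}X-\log\det X-(d+1).$$
Adding $\eta\operatorname{tr}(N_tX)$ to both sides yields
$$\begin{aligned}\Phi_{t+1}(M_{t+1})-\Phi_t(M_t)&\ge\operatorname{tr}\big((I+\eta N_t)X\big)-\log\det X-(d+1)\\&\ge\log\det(I+\eta N_t)\\&\ge\eta\operatorname{tr}N_t-\eta^2\|N_t\|_F^2.\end{aligned}$$
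The second step minimizes over $X\succ0$. The third uses $\log(1+x)\ge x-x^2$ for $x\ge-\frac12$.

Sum over $t$, and use $\Phi_{T+1}(M_{T+1})\le\Phi_{T+1}(M(p^*))$ and $\Phi_1(M_1)=-\log\det M(\nu)$. The lemma follows because $M(p^*)\succeq\kappa M(\nu)$. ∎

**Remark 11.** Let $\alpha=0$ and $\gamma=1$. Then $\int\ell_t\,dp_t=f_t(m_t)$, where $m_t$ is the mean of $p_t$. The proof of (11) therefore bounds $\mathbf E\sum_t(f_t(m_t)-f_t(z))$ by the right side of (11) without the term $(\gamma-\alpha)T$. Take $\kappa=k^4d\sqrt{L/T}$, assumed at most one, and $\eta=\kappa/(4C_0k^8d)$. For a fixed loss, the average of $m_1,\dots,m_T$ then has expected error at most $Ck^4d\sqrt{L/T}$ relative to the best point of $K_0$.

## Appendix C. Proof of Corollary 7

The homogeneous parts of (2) are bounded on $\mathbb B$ by $\frac12$, $\frac1{24}$ and $\frac3{16}$. Thus $f_\theta\in\mathcal A$, and Theorem 5 gives the lower bound.

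For the upper bound, let $f\in\mathcal A$, $a\in\mathbb B$ and $\|v\|=1$. By homogeneity, $|f^{(j)}(a+rv)|\le(3/4)^j$ for $0\le r\le\frac12$. Applying the Markov brothers' inequality twice on this interval gives
$$\|\nabla^2f^{(j)}(a)\|_{\rm op}\le16j^4(3/4)^j.$$
Choose $2\le k\le CL$ such that $\tau=\sum_{j>k}16j^4(3/4)^j\le T^{-2}$. On $\mathbb B$, the tail $\sum_{j>k}f^{(j)}$ and its Hessian are both bounded by $\tau$. Consequently
$$\tilde f(a)=\frac{\sum_{j\le k}f^{(j)}(a)+\tau\|a\|^2+\tau}{1+3\tau}$$
belongs to $\mathcal C_k(\mathbb B)$ and satisfies $|\tilde f-f|\le3\tau$ on $\mathbb B$.

Run the policy of Theorem 6 in S2, replacing each $Y_t$ by a Bernoulli variable with mean $Y_t$. Given what the policy has seen and drawn, this variable is Bernoulli with mean $f_t(a_t)$. Couple the run with one that receives Bernoulli observations of $\tilde f_1,\dots,\tilde f_T$. The two runs differ with probability at most $3\tau T$, so their regrets differ by at most $3\tau T^2+6\tau T\le9$. Theorem 6 bounds the regret of the second run by $Ck^5\sqrt L\,\rho(d,T)$, which completes the proof. ∎
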